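\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{te}{Theorem}[section]
\newtheorem{pr}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\newtheorem{lem}[te]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\newtheorem{rem}[te]{Remark}
\newtheorem{prob}[te]{Problem}
\newcommand{\Gam}{\Gamma}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sm}{\setminus}
\newcommand{\Aut}{\mathrm{Aut}}

\begin{document}
\title[Vertex kernels and the Moufang condition]
{Vertex kernels, iterated commutators, and the Moufang condition
for generalized polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a thick generalized $n$-gon is Moufang provided that, for every
vertex $v$, the automorphisms fixing all neighbours of $v$ act transitively on
the vertices opposite $v$. Thus each of the $k$-Moufang conditions of
Van Maldeghem and Weiss implies the Moufang condition, for every $n$ and without
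any finiteness assumption. As applications, we identify the groups with a
spherical $BN$-pair of rank $2$ whose maximal parabolic subgroups have a
Levi-type factorization, with no nilpotency hypothesis, and we characterize
Moufang polygons by means of projectivities. The main tool is an interpolation
formula for the elements of a vertex kernel, obtained by expanding an iterated
commutator.
\end{abstract}

\maketitle

\section*{Introduction}

Generalized polygons entered mathematics in 1959 through Tits' work on triality
\cite{Tits59}, and from the outset a central question has been how much symmetry
is needed to force such a geometry to be of algebraic origin. The classical answer
is the Moufang condition. A Moufang $n$-gon exists only for $n\in\{3,4,6,8\}$, by
theorems of Tits \cite{Tits76} and Weiss \cite{Weiss79}, and all Moufang polygons
have been determined by Tits and Weiss \cite{TW}. For finite polygons, a strongly
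transitive group of automorphisms is already enough \cite{BVM}. For infinite ones
it is not, since free constructions yield strongly transitive $n$-gons for every
$n$; cf.\ \cite{Tits77} and \cite{Tent00}. A good deal of work has therefore gone
into conditions lying between these two. We mention the classification of split
$BN$-pairs of rank $2$, due to Fong and Seitz \cite{FS} in the finite case and
obtained in general in \cite{TVM}, \cite{Tent04a}, and \cite{DHTV}, and the results
on half Moufang quadrangles in \cite{Tent04b} and \cite{HVM06}.

The present paper is concerned with the scale of conditions introduced by
Van Maldeghem and Weiss \cite{VMW}; see also \cite[Sec.~6.8]{VM}. For
$2\le k\le n$, a generalized $n$-gon is \emph{$k$-Moufang} if, for every path of
length $k$, the automorphisms fixing all neighbours of its inner vertices permute
the apartments through the path transitively. The case $k=n$ is the Moufang
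condition. The case $k=2$ is the weakest: it asks only that the kernel of each
vertex stabilizer be transitive on the opposite vertices. Van Maldeghem and Weiss
observed that $k$-Moufang polygons are Moufang when $k\geq4$, and dealt with finite
polygons, leaving the cases $k=2,3$ for infinite ones. To our knowledge, the
subsequent results are restricted to small $n$; see Haot and Van Maldeghem
\cite{HVM04} for quadrangles, and Tent \cite{Tent05} for $n\le 6$.

Our main result, Theorem~\ref{Thm:Main}, settles the problem in general:
\emph{every $2$-Moufang generalized polygon is Moufang}. In particular, this holds
for infinite octagons, and there is no $2$-Moufang $n$-gon for $n=7$ or $n>8$. The
proof for infinite polygons is elementary and uniform in $n$. It uses neither the
results for small $n$ nor the classification of Moufang polygons. Applications to
$BN$-pairs and to projectivities are given in Sections~\ref{Subsec:BN} and
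\ref{Sec:Geom}.

The argument has three ingredients. The first is an interpolation formula
(Lemma~\ref{Lem:Interp}). It is a familiar fact, used throughout the theory of
Moufang polygons, that taking a suitable commutator lengthens the path along which
an automorphism acts locally trivially; after $n-1$ steps the commutator vanishes.
We read this as saying that an element $g$ of the kernel at $v$ behaves like a
polynomial function on the set of neighbours of $v$. The value of a polynomial at
one point can be recovered from its values at other points. In the same way, given
a neighbour $w$, the element $g$ is a product of boundedly many conjugates of
$g^{\pm1}$ under automorphisms which move $w$.

The second ingredient is an induction along a root, in which the formula transfers
information from all neighbours of $v$ but one to the remaining neighbour. This
proves the theorem when all valencies are large (Section~\ref{Sec:Large}).

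The third is needed for semi-finite polygons, where one valency is finite and the
other is not. Here the induction works only up to finite index, and we finish by
means of Hindman's theorem, in the spirit of polynomial recurrence along IP-sets
\cite{BFM}. The outcome is that no semi-finite polygon is $2$-Moufang
(Section~\ref{Sec:Semi}).

\medskip
\textit{Contents}
\begin{enumerate}
\item[\S1.] Generalized polygons and Moufang conditions.
\item[\S2.] Polygons with transitive kernels.
\item[\S3.] Two geometric characterizations.
\item[\S4.] Iterated commutators.
\item[\S5.] Polygons of large valency.
\item[\S6.] Semi-finite polygons, and the proof of the main result.
\end{enumerate}

\section{Generalized polygons and Moufang conditions}

We begin by fixing notation and recording the standard facts to be used later.
General references are \cite{TW} and \cite{VM}.

\subsection{Definition of a generalized polygon}
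Let $n\geq3$. A \emph{generalized $n$-gon} is a connected bipartite graph $\Gam$ of
diameter $n$ and girth $2n$. All polygons in this paper are \emph{thick}; that is,
the set $\Gam(v)$ of neighbours of a vertex $v$ always has at least three elements.
The two parts of the bipartition are the \emph{types}. A \emph{$k$-path} is a
sequence $(x_0,\ldots,x_k)$ of consecutively adjacent vertices with
$x_{i-1}\neq x_{i+1}$. A \emph{root} is an $n$-path, an \emph{apartment} is a
circuit of length $2n$, and two vertices are \emph{opposite} if their distance is
$n$. We write $\cA(\alpha)$ for the set of apartments containing the root $\alpha$.
Unless stated otherwise, the vertices of a root named $\alpha$ are
$x_0,\ldots,x_n$.

Groups act from the left, and ${}^kg:=kgk^{-1}$. The following facts are well known.
\begin{enumerate}
\item[(P1)] Vertices at distance less than $n$ are joined by a unique shortest
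path. If $v$ and $y$ are opposite, then each $u\in\Gam(v)$ lies on a unique root
from $v$ to $y$.
\item[(P2)] Every $(n+1)$-path lies in a unique apartment. Hence the pointwise
stabilizer of a root $\alpha$ acts equivalently on the three sets $\cA(\alpha)$,
$\Gam(x_0)\sm\{x_1\}$, and $\Gam(x_n)\sm\{x_{n-1}\}$.
\item[(P3)] Vertices of the same type have the same valency. If $n$ is odd, then
all vertices have the same valency.
\item[(P4)] An automorphism which fixes a root $\alpha$, as well as all neighbours
of $x_0$ and of $x_1$, is trivial \cite[(3.7)]{TW}. Equivalently, an automorphism
is trivial if it fixes an apartment pointwise, together with all neighbours of two
adjacent vertices of that apartment.
\end{enumerate}

\subsection{Kernels and the $k$-Moufang condition}
Let $G\leq\Aut(\Gam)$. The \emph{kernel} $G_v^{[1]}$ at a vertex $v$ is the group
of those elements of the stabilizer $G_v$ which fix $\Gam(v)$ pointwise. We set
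$G^{[1]}_{v_1,\ldots,v_r}:=G^{[1]}_{v_1}\cap\cdots\cap G^{[1]}_{v_r}$. For a root
$\alpha$, we denote by $G_\alpha$ its pointwise stabilizer, and we put
\[
K_i(\alpha):=G_\alpha\cap G^{[1]}_{x_i}\quad(0\le i\le n).
\]
These are normal subgroups of $G_\alpha$. If $G=\Aut(\Gam)$, then
$K_1(\alpha)\cap\cdots\cap K_{n-1}(\alpha)$ is the \emph{root group} of $\alpha$.
It acts freely on $\cA(\alpha)$, by (P4).

\begin{de}
(a) Let $2\le k\le n$, and let $G=\Aut(\Gam)$. The polygon $\Gam$ is
\emph{$k$-Moufang} if, for every $k$-path $(x_0,\ldots,x_k)$, the group
$G^{[1]}_{x_1,\ldots,x_{k-1}}$ is transitive on the apartments containing that
path. It is \emph{Moufang} if it is $n$-Moufang.

(b) Let $G\le\Aut(\Gam)$ be arbitrary. A vertex $v$ is a \emph{centre} for $G$ if
$G_v^{[1]}$ is transitive on the vertices opposite $v$. We say that $G$ has
\emph{transitive kernels} if every vertex is a centre for $G$.
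\end{de}

By (P1), the apartments through a $2$-path $(w,v,u)$ correspond bijectively to the
vertices opposite $v$. So $\Gam$ is $2$-Moufang if, and only if, $\Aut(\Gam)$ has
transitive kernels.

\begin{lem}\label{Lem:Ki}
Let $\alpha$ be a root, and let $1\le i\le n-1$. Suppose that $x_i$ is a centre for
$G$, or that $G=\Aut(\Gam)$ and $\Gam$ is $k$-Moufang for some $k$. Then
$K_i(\alpha)$ is transitive on $\cA(\alpha)$.
\end{lem}

\begin{proof}
Let $\Sigma,\Sigma'\in\cA(\alpha)$. In either case, there is an element
$g\in G^{[1]}_{x_i}$ with $g\Sigma=\Sigma'$; in the second case, use a $k$-subpath
of $\alpha$ having $x_i$ as an inner vertex. Since $g$ fixes the path
$(x_{i-1},x_i,x_{i+1})$, and both circuits contain $\alpha$, it fixes $\alpha$.
\end{proof}

\subsection{Factorization along an apartment}
Let $v$ and $y$ be opposite vertices. For $u\in\Gam(v)$ and $1\le i\le n-1$, we
denote by $Y_i(u)$ the group of those elements of $G_v^{[1]}$ which fix the initial
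$(n-i)$-path of the root from $v$ to $y$ through $u$. We also set
$D:=G_v^{[1]}\cap G_y$. Note that $D$ fixes every root from $v$ to $y$, that
$Y_{n-1}(u)=G_v^{[1]}$, and that
\begin{equation}\label{Eq:YConj}
{}^kY_i(u)=Y_i(ku)\quad(k\in G_v\cap G_y).
\end{equation}
Given distinct $u,w\in\Gam(v)$, we label the apartment through $w,v,u$, and $y$ as
$(z_j)_{j\in\mathbb{Z}/2n}$, where
\begin{equation}\label{Eq:Label}
z_{-1}=w,\quad z_0=v,\quad z_1=u,\quad z_n=y,
\end{equation}
and we put $\alpha_j:=(z_{-j},\ldots,z_{n-j})$ for $1\le j\le n-1$. Thus $w$ and
$v$ occupy the positions $j-1$ and $j$ in the root $\alpha_j$. The next lemma is a
form of the usual decomposition into root subgroups.

\begin{lem}\label{Lem:Fact}
Let $1\le i\le n-1$. For $1\le j\le i$, let $A_j$ be a subgroup of $K_j(\alpha_j)$
which is transitive on $\cA(\alpha_j)$. Then the following hold.
\begin{enumerate}
\item[(i)] If $y'$ is opposite $v$, and the root from $v$ to $y'$ through $u$ begins
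with $(z_0,\ldots,z_{n-i})$, then $y'\in A_i\cdots A_1y$.
\item[(ii)] $Y_i(u)=A_i\cdots A_1D$.
\end{enumerate}
In particular, if $G$ has transitive kernels, then
$Y_i(u)=K_i(\alpha_i)\cdots K_1(\alpha_1)$.
\end{lem}

\begin{proof}
The group $A_i$ fixes $z_0,\ldots,z_{n-i}$ and is transitive on
$\Gam(z_{n-i})\sm\{z_{n-i-1}\}$. So there is an $a\in A_i$ such that the root from
$v$ to $a^{-1}y'$ through $u$ begins with $(z_0,\ldots,z_{n-i+1})$, and (i) follows
by induction on $i$. Applying (i) to $y'=gy$ with $g\in Y_i(u)$ gives one inclusion
in (ii); the other is clear. The last assertion follows from Lemma~\ref{Lem:Ki} and
the inclusion $D\le K_1(\alpha_1)$.
\end{proof}

Lemma~\ref{Lem:Ki}, together with Part (i) of Lemma~\ref{Lem:Fact} for $i=n-1$,
yields the following.

\begin{co}\label{Cor:Weakest}
If $\Gam$ is $k$-Moufang for some $k$, in particular if it is Moufang, then $\Gam$
is $2$-Moufang.
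\end{co}

\subsection{Induced groups}\label{Subsec:Induced}
Suppose that $G$ has transitive kernels, and that to each root $\alpha$ we have
assigned a subgroup $A(\alpha)\le G_\alpha$ such that
$A(g\alpha)={}^gA(\alpha)$ for all $g\in G$. The group $G^{[1]}_{x_0}$ is transitive
on the roots beginning with $(x_0,x_1)$, by (P1), and it acts trivially on
$\Gam(x_0)$. Hence the permutation group induced by $A(\alpha)$ on $\Gam(x_0)$
depends only on the pair $(x_0,x_1)$. We denote it by $\bar A(x_0,x_1)$. Every
$g\in G$ transforms $\bar A(x_0,x_1)$ into $\bar A(gx_0,gx_1)$. This applies, for
instance, to $A=K_1$ and to $A=K_2$.

\section{Polygons with transitive kernels}

\subsection{The general result}
We can now state our main result.

\begin{te}\label{Thm:Main}
Let $\Gam$ be a thick generalized $n$-gon, $n\geq3$, and let $G\le\Aut(\Gam)$ have
transitive kernels. Then $\Gam$ is Moufang. Moreover, if $\Gam$ is infinite, then
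all its valencies are infinite, and $G$ contains every root group of $\Gam$.
\end{te}

The proof occupies Sections~\ref{Sec:Comm}--\ref{Sec:Semi}, and is completed in
Section~\ref{Subsec:Proof}. Combining the theorem with Corollary~\ref{Cor:Weakest}
and the theorem of Tits and Weiss on the possible values of $n$
\cite[(17.1)]{TW}, we obtain the following.

\begin{co}\label{Cor:kMoufang}
Let $2\le k\le n$. Every $k$-Moufang generalized $n$-gon is Moufang. In particular,
such a polygon exists only if $n\in\{3,4,6,8\}$.
\end{co}

\subsection{Groups with a $BN$-pair}\label{Subsec:BN}
Let $G$ be a group with a $BN$-pair whose Weyl group is dihedral of order $2n$,
where $n\geq3$. Let $P_1$ and $P_2$ be the two subgroups lying strictly between $B$
and $G$, and let $n_0\in N$ represent the longest element of the Weyl group. The
coset graph $\Gam$ on $G/P_1\sqcup G/P_2$ is a thick generalized $n$-gon. Put
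$i'=i$ if $n$ is even, and $i'=3-i$ if $n$ is odd. The vertices opposite $P_i$ are
then the cosets of $P_{i'}$ contained in the double coset $P_in_0P_{i'}$.

\begin{co}\label{Cor:BN}
Suppose that, for $i=1,2$, the group $P_i$ has a normal subgroup $Q_i\le B$ such that
\[
P_i=Q_i\cdot(P_i\cap n_0P_{i'}n_0^{-1}).
\]
Then $\Gam$ is Moufang, and $n\in\{3,4,6,8\}$. If $(G:B)$ is infinite, then the
image of $G$ in $\Aut(\Gam)$ contains all root groups.
\end{co}

\begin{proof}
Being normal in $P_i$ and contained in $B$, the group $Q_i$ fixes every neighbour of
the vertex $P_i$. The factorization says that $P_in_0P_{i'}=Q_in_0P_{i'}$; that is,
$Q_i$ is transitive on the opposite vertices. Since $G$ is transitive on the vertices
of each type, its image has transitive kernels, and Theorem~\ref{Thm:Main} applies.
\end{proof}

{\footnotesize
\begin{rem}
The groups $Q_i$ play the part of unipotent radicals. In contrast to the theory of
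split $BN$-pairs, nothing is assumed about their structure, and the factorizations
need not be semidirect.
\end{rem}}

\section{Two geometric characterizations}\label{Sec:Geom}

\subsection{Projectivities}
For opposite vertices $y$ and $v$, the \emph{perspectivity}
$[y,v]:\Gam(y)\rightarrow\Gam(v)$ sends $x_1$ to $x_{n-1}$, for each root $\alpha$
from $y$ to $v$.

\begin{co}
A generalized polygon $\Gam$ is Moufang if, and only if, for every vertex $v$ and
all $y,y'$ opposite $v$, the projectivity
$[v,y']\circ[y,v]:\Gam(y)\rightarrow\Gam(y')$ is induced by an automorphism of
$\Gam$ fixing $v$.
\end{co}

\begin{proof}
If an automorphism $g$ fixes $v$ and maps $y$ to $y'$, then
$g\circ[y,v]=[y',v]\circ g$ on $\Gam(y)$. So $g$ induces the projectivity in
question precisely when it fixes $\Gam(v)$ pointwise. The stated condition is
therefore the $2$-Moufang condition. Now apply Theorem~\ref{Thm:Main} and
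Corollary~\ref{Cor:Weakest}.
\end{proof}

\subsection{Four centres suffice}
Two edges are \emph{opposite} if each vertex of one is opposite a vertex of the
other.

\begin{co}\label{Cor:Four}
If the four vertices of two opposite edges of $\Gam$ are centres for $\Aut(\Gam)$,
then $\Gam$ is Moufang.
\end{co}

\begin{proof}
Call an edge \emph{good} if both of its vertices are centres. The stabilizer of a
good edge $\{v,w\}$ is transitive on the opposite edges. Indeed, the kernel at $v$
moves the vertex of such an edge which is opposite $v$ to a prescribed vertex $y$.
After that, Lemma~\ref{Lem:Ki}, applied with $i=1$ to the root from $v$ to $y$
through $w$, adjusts the other vertex.

Let $\mathcal E$ be the set of good edges which are opposite some good edge. This
set is non-empty, and by the above it contains every edge opposite one of its
members. By thickness, two edges with a common vertex have a common opposite edge.
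Since $\Gam$ is connected, $\mathcal E$ contains all edges, and
Theorem~\ref{Thm:Main} applies.
\end{proof}

{\footnotesize
\begin{rem}
A single good edge is not enough, as is shown by the projective planes over
non-alternative semifields.
\end{rem}

\begin{prob}
For which $n$ does it suffice to assume that all vertices of one type are centres?
Our proof uses both types in Lemma~\ref{Lem:Comm}.
\end{prob}}

\section{Iterated commutators}\label{Sec:Comm}

From now on, $\Gam$ is a thick generalized $n$-gon, and $G\le\Aut(\Gam)$ has
transitive kernels. By Lemma~\ref{Lem:Ki}, the group $K_i(\alpha)$ is transitive on
$\cA(\alpha)$ for every root $\alpha$ and for $1\le i\le n-1$.

\subsection{Lengthening a path}
We start with the standard commutator calculation.

\begin{lem}\label{Lem:Comm}
Let $\beta=(b_0,\ldots,b_n)$ be a root.
\begin{enumerate}
\item[(i)] If $1\le j\le n-1$, $g\in G^{[1]}_{b_0,\ldots,b_{j-1}}$, and
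$k\in K_j(\beta)$, then $g^{-1}\cdot{}^kg\in G^{[1]}_{b_0,\ldots,b_j}$.
\item[(ii)] $G^{[1]}_{b_0,\ldots,b_{n-1}}=1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) As $k$ fixes $\beta$, it normalizes $G^{[1]}_{b_0,\ldots,b_{j-1}}$, so this
group contains $g^{-1}\cdot{}^kg$. As $g$ fixes $b_j$, it normalizes
$G^{[1]}_{b_j}$, so this group contains $(g^{-1}kg)k^{-1}=g^{-1}\cdot{}^kg$.

(ii) The group in question fixes $\beta$, so (P4) applies.
\end{proof}

Given $g\in G^{[1]}_{b_0}$ and elements $k_j\in K_j(\beta)$ for $1\le j\le n-1$,
define
\begin{equation}\label{Eq:Iter}
g_0:=g,\qquad g_j:=g_{j-1}^{-1}\cdot{}^{k_j}g_{j-1}\quad(1\le j\le n-1).
\end{equation}
By Lemma~\ref{Lem:Comm}, we have
\begin{equation}\label{Eq:Vanish}
g_{n-1}=1.
\end{equation}
For a set $S=\{s_1<\cdots<s_r\}$ of indices, we write
$k_S:=k_{s_r}\cdots k_{s_1}$, with $k_\varnothing:=1$.

\subsection{The interpolation formula}
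Our next result is the key to all that follows.

\begin{lem}\label{Lem:Interp}
Let $v$ be a vertex with $|\Gam(v)|>2^{n-2}+1$, let $y$ be opposite $v$, and let
$w\in\Gam(v)$. Then every $g\in G_v^{[1]}$ is a product of $2^{n-1}-1$ elements of
the form $({}^kg)^{\pm1}$, where $k\in G_v\cap G_y$ and $kw\neq w$.
\end{lem}

\begin{proof}
Choose a root $\beta=(b_0,\ldots,b_n)$ from $v$ to $y$ with $b_1\neq w$. The group
$K_j(\beta)$ is transitive on the set $\Gam(v)\sm\{b_1\}$, which contains $w$ and has
more than $2^{n-2}$ elements. For $j=1,\ldots,n-1$ in turn, we can therefore choose
$k_j\in K_j(\beta)$ such that
\[
k_j^{-1}w\notin\big\{k_Sw:\,S\subseteq\{1,\ldots,j-1\}\big\}.
\]
Then $k_Sw\neq w$ for every non-empty subset $S$ of $\{1,\ldots,n-1\}$.

By induction on $j$, the element $g_j$ defined in (\ref{Eq:Iter}) is a product, in a
suitable order and with suitable signs, of $2^j$ factors $({}^{k_S}g)^{\pm1}$, one for
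each subset $S$ of $\{1,\ldots,j\}$. Thus (\ref{Eq:Vanish}) takes the form
$p\,g^{\pm1}q=1$, where $p$ and $q$ together comprise the $2^{n-1}-1$ factors with
$S\neq\varnothing$. Solving for $g$ gives the result.
\end{proof}

\section{Polygons of large valency}\label{Sec:Large}

Throughout this section, we assume that every vertex of $\Gam$ has more than
$2^{n-2}+1$ neighbours, so that Lemma~\ref{Lem:Interp} is available everywhere. For a
root $\alpha$, set
\[
R_i(\alpha):=K_i(\alpha)\cap K_{i+1}(\alpha)\quad(1\le i\le n-2).
\]
By (P4), this group acts freely on $\cA(\alpha)$. We show first that it is transitive,
and then that it does not depend on $i$.

\subsection{Two adjacent vertices}

\begin{pr}\label{Prop:Two}
For every root $\alpha$ and for $1\le i\le n-2$, the group $R_i(\alpha)$ acts regularly
on $\cA(\alpha)$.
\end{pr}

\begin{proof}
With the notation of Section~\ref{Subsec:Induced}, consider the following assertion.
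\begin{enumerate}
\item[$(\mathrm A_i)$] For every root $\alpha$, the group $K_i(\alpha)$ induces on
$\Gam(x_{i-1})$ a subgroup of $\bar K_1(x_{i-1},x_i)$.
\end{enumerate}
Assertion $(\mathrm A_1)$ holds by definition. Let $1\le i\le n-2$, and assume
$(\mathrm A_1),\ldots,(\mathrm A_i)$. It suffices to deduce that $R_i(\alpha)$ is
transitive for every $\alpha$, and that $(\mathrm A_{i+1})$ holds.

Fix $\alpha$ and $\Sigma\in\cA(\alpha)$. Put $v=x_i$ and $w=x_{i+1}$, and let $y$ be
the vertex of $\Sigma$ opposite $v$. Let $u\in\Gam(v)\sm\{w\}$. With the labelling
(\ref{Eq:Label}), Lemma~\ref{Lem:Fact} gives
$Y_i(u)=K_i(\alpha_i)\cdots K_1(\alpha_1)$. Since $w$ and $v$ occupy the positions
$j-1$ and $j$ in $\alpha_j$, the assertions $(\mathrm A_j)$ for $j\le i$ show that
\begin{equation}\label{Eq:Short}
Y_i(u)\text{ induces on $\Gam(w)$ a subgroup of $\bar K_1(w,v)$ whenever $u\neq w$.}
\end{equation}
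Now let $g\in K_i(\alpha)$. Then $g\in Y_i(w)$. By Lemma~\ref{Lem:Interp} and
(\ref{Eq:YConj}), $g$ is a product of elements of groups $Y_i(u)$ with $u\neq w$. By
(\ref{Eq:Short}), it therefore induces on $\Gam(w)$ an element of $\bar K_1(w,v)$.

Let $\alpha'$ be the root in $\Sigma$ beginning with $(w,v)$, and choose
$h\in K_1(\alpha')$ agreeing with $g$ on $\Gam(w)$. Then $h$ fixes $x_{i+2}$ as well as
$\alpha'$, so it fixes $\Sigma$ pointwise. It follows that $gh^{-1}$ fixes $\alpha$,
$\Gam(v)$, and $\Gam(w)$ pointwise. Thus $gh^{-1}\in R_i(\alpha)$, and
$gh^{-1}\Sigma=g\Sigma$. Since $K_i(\alpha)$ is transitive on $\cA(\alpha)$, so is
$R_i(\alpha)$.

Finally, let $g\in K_{i+1}(\alpha)$, and choose $r\in R_i(\alpha)$ with
$r\Sigma=g\Sigma$. The element $r^{-1}g$ fixes $\Sigma$ and $\Gam(x_{i+1})$ pointwise.
So it lies in $K_1(\alpha'')$, where $\alpha''$ is the root in $\Sigma$ beginning with
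$(x_i,x_{i+1})$. As $r$ is trivial on $\Gam(x_i)$, the element $g$ induces there an
element of $\bar K_1(x_i,x_{i+1})$. This proves $(\mathrm A_{i+1})$.
\end{proof}

\subsection{A common complement}
By Proposition~\ref{Prop:Two}, for adjacent vertices $u$ and $v$, the group
$\bar R_1(u,v)$ is regular on $\Gam(u)\sm\{v\}$. Fix a vertex $v$. For $u\in\Gam(v)$,
define
\[
V_u:=\big\{g\in G_v^{[1]}:\,\text{$g$ induces on $\Gam(u)$ an element of
$\bar R_1(u,v)$}\big\}.
\]
We have ${}^kV_u=V_{ku}$ for $k\in G_v$. In particular, $V_u$ is a normal subgroup of
$G_v^{[1]}$. Fix also a vertex $y$ opposite $v$, and let $D=G_v^{[1]}\cap G_y$ as
before.

\begin{lem}\label{Lem:Semi}
For every $w\in\Gam(v)$, we have $G_v^{[1]}=V_w\rtimes D$.
\end{lem}

\begin{proof}
An element of $V_w\cap D$ fixes a vertex in $\Gam(w)\sm\{v\}$, hence all of them, and
so it is trivial by (P4). Next, choose $u\in\Gam(v)\sm\{w\}$, and apply
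Lemma~\ref{Lem:Fact} with $i=n-1$ and
\[
A_1=R_1(\alpha_1),\qquad A_j=R_{j-1}(\alpha_j)\quad(2\le j\le n-1).
\]
The group $A_1$ lies in $V_w$ by definition. The other groups $A_j$ fix $\Gam(w)$
pointwise, so they too lie in $V_w$. Hence $G_v^{[1]}=A_{n-1}\cdots A_1D=V_wD$.
\end{proof}

\begin{pr}\label{Prop:Common}
The group $V_u$ does not depend on $u\in\Gam(v)$.
\end{pr}

\begin{proof}
For $g\in G_v^{[1]}$, define a function $\varphi_g:\Gam(v)\rightarrow D$ by the
condition $g\in V_u\,\varphi_g(u)$. By Lemma~\ref{Lem:Semi}, the map
$g\mapsto\varphi_g(u)$ is a homomorphism with kernel $V_u$. We have to show that every
function $\varphi_g$ is constant. Note that, if $k\in G_v\cap G_y$ centralizes $D$, then
\begin{equation}\label{Eq:Shift}
\varphi_{\,{}^kg}(ku)=\varphi_g(u)\quad(u\in\Gam(v)).
\end{equation}

Let $\beta=(b_0,\ldots,b_n)$ be a root from $v$ to $y$. Then $D=K_0(\beta)$. For
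$1\le j\le n-1$, put $C_j:=R_{\min(j,n-2)}(\beta)$. This is a subgroup of $K_j(\beta)$
acting regularly on $\Gam(v)\sm\{b_1\}$, a set on which $D$ acts trivially. So $C_j$ and
$D$ are normal subgroups of $G_\beta$ with trivial intersection, and $C_j$ centralizes
$D$.

Suppose that some $\varphi_g$ is not constant. Choose $j\geq0$ maximal such that
$G^{[1]}_{b_0,\ldots,b_j}$ contains an element $g$ with $\varphi_g$ not constant. By
Lemma~\ref{Lem:Comm}(ii), we have $j\le n-2$. Let $k\in C_{j+1}$. By
Lemma~\ref{Lem:Comm}(i) and the maximality of $j$, the function belonging to
$g^{-1}\cdot{}^kg$ is constant. By (\ref{Eq:Shift}), its value at $ku$ is
$\varphi_g(ku)^{-1}\varphi_g(u)$, and this equals $1$ for $u=b_1$. Hence $\varphi_g$ is
invariant under $C_{j+1}$, and so it takes a single value $d$ on $\Gam(v)\sm\{b_1\}$.

The element $h:=gd^{-1}$ thus lies in $V_u$ for all $u\neq b_1$. Consequently,
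${}^kh\in V_{b_1}$ whenever $k\in G_v$ moves $b_1$. By Lemma~\ref{Lem:Interp}, applied to
$h$ with $w=b_1$, we conclude that $h\in V_{b_1}$. This says that $\varphi_g(b_1)=d$, so
$\varphi_g$ is constant after all, a contradiction.
\end{proof}

\begin{co}\label{Cor:Large}
For every root $\alpha$, the group $G$ contains the root group of $\alpha$, and this group
is transitive on $\cA(\alpha)$.
\end{co}

\begin{proof}
Let $1\le i\le n-3$, and apply Proposition~\ref{Prop:Common} with $v=x_{i+1}$. We find
that $R_i(\alpha)\le V_{x_i}=V_{x_{i+2}}$. So $R_i(\alpha)$ induces on
$\Gam(x_{i+2})\sm\{x_{i+1}\}$ a subgroup of a regular group. Since it fixes $x_{i+3}$, it
acts trivially there; that is, $R_i(\alpha)\le R_{i+1}(\alpha)$. It follows that
$R_1(\alpha)$ fixes all neighbours of $x_1,\ldots,x_{n-1}$, and so lies in the root group
of $\alpha$. (For $n=3$ this holds by definition.) The root group acts freely on
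$\cA(\alpha)$, while $R_1(\alpha)$ is transitive by Proposition~\ref{Prop:Two}. Hence the
two groups coincide.
\end{proof}

\section{Semi-finite polygons, and the proof of the main result}\label{Sec:Semi}

In Sections~\ref{Subsec:Virt} and \ref{Subsec:Rec}, we suppose that $\Gam$ has vertices
of infinite valency, to be called \emph{points}, as well as vertices of finite valency,
to be called \emph{lines}, and we derive a contradiction. By (P3), the points and the
lines form the two types, and $n$ is even. A \emph{point root} is a root whose two ends
are points.

\subsection{Root groups up to finite index}\label{Subsec:Virt}
If a point $v$ lies in an apartment $\Sigma$, then, by (P4), the pointwise stabilizer of
$\Sigma$ in $G_v^{[1]}$ acts faithfully on the finite set $\Gam(w)$, where $w$ is a
neighbour of $v$ in $\Sigma$. This gives the first two of the following observations; the
third is clear.
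\begin{enumerate}
\item[(F1)] If $\alpha$ is a point root and $i$ is even, $2\le i\le n-2$, then
$K_i(\alpha)$ acts transitively, with finite stabilizers, on the infinite set
$\cA(\alpha)$.
\item[(F2)] If the ends of $\alpha$ are lines and $i$ is odd, then $K_i(\alpha)$ is
finite.
\item[(F3)] If $\alpha$ is a point root and $i$ is odd, then $K_i(\alpha)$ has finite
index in $G_\alpha$.
\end{enumerate}
For a line $w$, let $U_w$ be the group of those $g\in G_w^{[1]}$ which induce on $\Gam(v)$
an element of $\bar K_2(v,w)$, for every $v\in\Gam(w)$. This is a normal subgroup of $G_w$.
For a point root $\alpha$, we have
\begin{equation}\label{Eq:Base}
K_1(\alpha)\cap K_2(\alpha)\le U_{x_1}.
\end{equation}
Indeed, the left-hand side is trivial on $\Gam(x_2)$, and for each
$v\in\Gam(x_1)\sm\{x_2\}$ it is contained in the group $K_2$ of the root
$(v,x_1,\ldots,x_n)$.

\begin{pr}\label{Prop:Virt}
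For every point root $\alpha$, the group $K_1(\alpha)\cap\cdots\cap K_{n-1}(\alpha)$ is
infinite.
\end{pr}

\begin{proof}
For even $i$ with $2\le i\le n-2$, consider the following assertion.
\begin{enumerate}
\item[$(\mathrm B_i)$] For every point root $\alpha$, the image of $K_i(\alpha)$ in
$G_{x_{i-1}}/U_{x_{i-1}}$ is finite.
\end{enumerate}
Assertion $(\mathrm B_2)$ follows from (\ref{Eq:Base}) and (F3). Let $i\le n-4$, and assume
$(\mathrm B_2),(\mathrm B_4),\ldots,(\mathrm B_i)$. We shall prove $(\mathrm B_{i+2})$, and
also that $K_i(\alpha)\cap K_{i+2}(\alpha)$ has finite index in both $K_i(\alpha)$ and
$K_{i+2}(\alpha)$. This suffices: by induction the groups
$K_2(\alpha),K_4(\alpha),\ldots,K_{n-2}(\alpha)$ are then commensurable, so that, by (F3),
the intersection in the proposition has finite index in the infinite group $K_2(\alpha)$.

Let $\alpha$ be a point root, put $v=x_i$ and $w=x_{i+1}$, and let $y$ be the vertex
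opposite $v$ in some apartment containing $\alpha$. Write $Q:=G_w/U_w$. For
$u\in\Gam(v)\sm\{w\}$, Lemma~\ref{Lem:Fact} gives
$Y_i(u)=K_i(\alpha_i)\cdots K_1(\alpha_1)$. For odd $j$, the factor $K_j(\alpha_j)$ is
finite by (F2). For even $j$, it has finite image in $Q$ by $(\mathrm B_j)$. Hence $Y_i(u)$
has finite image in $Q$.

Let $\beta$ be the root from $v$ to $y$ through $w$, and put
$F:=K_1(\beta)\cap K_2(\beta)$. By (F1) and (F3), the group $F$ has only finitely many
orbits on $\Gam(v)\sm\{w\}$. By (\ref{Eq:Base}), it lies in $U_w$. In view of
(\ref{Eq:YConj}), the image of $Y_i(u)$ in $Q$ therefore depends only on the $F$-orbit of
$u$. So the union $\Xi$ of these images, taken over all $u\neq w$, is a finite set. By
Lemma~\ref{Lem:Interp}, the image of any element of $K_i(\alpha)\le Y_i(w)$ is a product of
$2^{n-1}-1$ elements of $\Xi$. We conclude that $H:=K_i(\alpha)\cap U_w$ has finite index in
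$K_i(\alpha)$.

The group $H$ induces on $\Gam(x_{i+2})$ a subgroup of $\bar K_2(x_{i+2},w)$ which fixes
$x_{i+3}$. By (F1), this subgroup is finite. So $H':=H\cap K_{i+2}(\alpha)$ has finite index
in $K_i(\alpha)$, and hence has finitely many orbits on $\cA(\alpha)$. By (F1) again, $H'$
has finite index in $K_{i+2}(\alpha)$. Since $H'\le U_{x_{i+1}}$, assertion
$(\mathrm B_{i+2})$ follows as well.
\end{proof}

\subsection{A recurrence argument}\label{Subsec:Rec}
We need Hindman's theorem in the following form.\footnote{Apply
\cite[Theorem~5.8]{HS} to a non-principal idempotent ultrafilter on the opposite group of
$E$. Such an idempotent exists because the non-principal ultrafilters on an infinite group
form a compact right topological semigroup.}

\medskip
\noindent\emph{Let $E$ be an infinite group, and let $E\sm\{1\}$ be partitioned into finitely
many classes. Then there is a sequence $k_1,k_2,\ldots$ in $E$ such that the products $k_S$,
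where $S$ runs through the finite non-empty sets of indices, all lie in one class.}

\begin{pr}\label{Prop:Semi}
A polygon having both a finite and an infinite valency admits no group of automorphisms with
transitive kernels.
\end{pr}

\begin{proof}
Let $\beta=(b_0,\ldots,b_n)$ be a point root, with $v=b_0$ and $y=b_n$, and put
$E:=K_1(\beta)\cap\cdots\cap K_{n-1}(\beta)$. This group is infinite by
Proposition~\ref{Prop:Virt}, and it acts freely on $\Gam(v)\sm\{b_1\}$ by (P4). For
$u\in\Gam(v)$, let $(v,u,u^*,\ldots,y)$ be the root from $v$ to $y$ through $u$. Then
$(ku)^*=ku^*$ for $k\in E$.

Fix $w\in\Gam(v)\sm\{b_1\}$, and let $z$ be the neighbour of $y$ on the root from $v$ to $y$
through $w$. By Lemma~\ref{Lem:Ki}, applied with $i=1$ to the root $(b_1,v,w,\ldots,z)$, there
is an element $g\in G_v^{[1]}$ which fixes the path from $v$ to $z$ and moves $y$. We claim
that
\begin{equation}\label{Eq:OneZero}
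gu^*=u^*\iff u=w\qquad(u\in\Gam(v)).
\end{equation}
Clearly $g$ fixes $w^*$. If $u\neq w$, then $u$ is opposite $z$, so $u^*$ has distance $n-1$
from $z$. By (P1), $y$ is the only neighbour of $z$ at distance $n-2$ from $u^*$. So
$gu^*=u^*$ would imply $gy=y$. This proves (\ref{Eq:OneZero}).

For $h\in G_v^{[1]}$, let $\pi(h)$ be the permutation induced by $h$ on the finite set
$\Gam(w)$. By (\ref{Eq:OneZero}), the permutation $a:=\pi(g)$ fixes $w^*$, whereas
$\pi({}^kg)$ moves $w^*$ for all $k\in E\sm\{1\}$. Partition $E\sm\{1\}$ according to the value
of $\pi({}^kg)$. By Hindman's theorem, there are $k_1,\ldots,k_{n-1}\in E$ and a permutation
$b\neq a$ such that
\[
\pi({}^{k_S}g)=b\qquad(\varnothing\neq S\subseteq\{1,\ldots,n-1\}).
\]
Form the elements $g_j$ as in (\ref{Eq:Iter}). We claim that, for $1\le j\le n-1$,
\[
\pi(g_j)=(a^{-1}b)^{\pm1}\quad\text{and}\quad
\pi({}^{k_S}g_j)=1\quad(\varnothing\neq S\subseteq\{j+1,\ldots,n-1\}).
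\]
To see this, note that
\[
{}^{k_S}g_j=\big({}^{k_S}g_{j-1}\big)^{-1}\cdot{}^{k_{S\cup\{j\}}}g_{j-1}
\qquad(S\subseteq\{j+1,\ldots,n-1\}).
\]
For $j=1$, the right-hand side induces $a^{-1}b$ if $S=\varnothing$, and $b^{-1}b=1$
otherwise. For $j>1$, the claim follows from the same formula by induction. In particular,
$\pi(g_{n-1})\neq1$. As $k_j\in E\le K_j(\beta)$ for all $j$, this contradicts
(\ref{Eq:Vanish}).
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:Main}}\label{Subsec:Proof}
Suppose first that $\Gam$ is infinite. Having finite diameter, it has a vertex of infinite
valency. By Proposition~\ref{Prop:Semi}, all valencies are infinite, and
Corollary~\ref{Cor:Large} yields the remaining assertions of the theorem.

The finite case is known \cite{VMW}. For completeness, we deduce it from the following theorem
of Buekenhout and Van Maldeghem \cite{BVM} (due to Ostrom and Wagner \cite{OW} for $n=3$): a
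finite thick generalized $n$-gon is Moufang if its type-preserving automorphisms are transitive
on the $(n+1)$-paths beginning at a vertex of a given type.

Let $G_0$ be the type-preserving subgroup of $G$; it contains all the kernels. A path
$(x_0,\ldots,x_k)$ with $1\le k\le n$ is the final segment of some root. By Lemma~\ref{Lem:Ki},
its pointwise stabilizer in $G_0$ is therefore transitive on $\Gam(x_k)\sm\{x_{k-1}\}$. For
$k=1$, thickness and connectedness now show that $G_0$ is transitive on edges. By induction on
$k$, it is transitive on the $(n+1)$-paths beginning at a vertex of a given type. So $\Gam$ is
Moufang. \hfill$\Box$

{\footnotesize
\begin{rem}
The result quoted from \cite{BVM} rests on the classification of the finite simple groups. It is
needed here only for finite polygons having a valency of at most $2^{n-2}+1$, since all other
finite polygons are covered by Corollary~\ref{Cor:Large}.
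\end{rem}}

\end{document}
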